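\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\ii}{\mathrm i}
\newcommand{\ep}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\cM}{\mathcal M}
\newcommand{\cU}{\mathcal U}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\sA}{\mathscr A}
\newcommand{\sB}{\mathscr B}
\newcommand{\sS}{\mathscr S}
\newcommand{\sF}{\mathscr F}
\newcommand{\sV}{\mathscr V}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Var}{Var}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{\bf Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Diagonalization at all couplings]{Diagonalization at all couplings for quasi-periodic operators with monotone potentials and power-law hopping}
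\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We diagonalize quasi-periodic operators on $\Z^d$ with a smooth or meromorphic monotone potential of Maryland type and with power-law hopping of arbitrary size. The decay exponent of the hopping only has to exceed the Diophantine exponent of the frequency, and this condition is sharp. Uniform localization, dynamical localization and smoothness of the integrated density of states (IDS) follow at all couplings. The proof reduces the dual operator to a scalar cocycle and needs no iteration. For bounded monotone potentials and $d\ge3$, we show that diagonalization and dynamical localization fail at large hopping.
\end{abstract}

\maketitle

\section{Introduction}

A periodically kicked quantum rotor typically does not share the chaotic diffusion of its classical counterpart. Fishman, Grempel and Prange \cite{FGP82,GFP82} explained this by rewriting the Floquet eigenvalue problem as a lattice equation. For a linear dispersion law one obtains the operator
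\begin{equation}\label{model}
(H_x\psi)(n)=\ep\sum_{l\in\Z^d}\phi(l-n)\psi(l)+V(x-n\cdot\om)\psi(n),\qquad n\in\Z^d,
\end{equation}
with $V(x)=\tan\pi x$, known as the Maryland model. The hopping $\phi$ is determined by the kick, and it decays only like a power when the kick has finite smoothness. The Maryland model is exactly solvable, and for Diophantine $\om$ and rapidly decaying $\phi$ it is localized for every $\ep$ \cite{FP84,Sim85}.

It is natural to ask whether this is due to the tangent or only to its monotonicity. Bellissard, Lima and Scoppola \cite{BLS83} diagonalized \eqref{model} for meromorphic monotone $V$, exponentially decaying $\phi$ and small $\ep$; see also \cite{Cra83,Pos83}. Building on \cite{Shi23}, Shi and Wen \cite{SW23} extended this to power-law hopping by a Nash--Moser scheme. For $|\phi(n)|\le C|n|^{-s}$ their theorem needs $s>\tau+d$, where $\tau$ is the Diophantine exponent of $\om$. Non-analytic monotone potentials were treated in \cite{KPS22,CSZ24,KPS24}. The strongest result for power-law hopping is due to Cao, Shi and Wang \cite{CSW26}, who proved localization for Lipschitz monotone $V$ and $s>\tau$. All of these theorems require small $\ep$. Localization at all couplings is known for $d=1$ and nearest neighbor hopping \cite{JK19,Kac19,JK24}. For $d\ge2$ we know of no such result outside the exactly solvable case (cf.\ the overview in \cite{KPS24}).

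In this paper we remove the smallness condition, in every dimension and under the optimal decay assumption. The result covers all the self-adjoint potentials of \cite{BLS83,SW23} and their $C^\infty$ analogues. We also prove that it does not extend to the whole Lipschitz monotone class.

The argument goes as follows. The Cayley transform of $H_x$ is a loop of unitary operators which turns monotonically with $x$. This forces the Aubry dual to transport every state in one direction, so that its spectral density has rank one at every energy. The dual solutions therefore form a line bundle with a scalar cocycle, and a single cohomological equation remains to be solved. The Cayley transform and the cohomological equation come from the solution of the Maryland model. Finite-dimensional reductions of long-range dual operators were introduced by Ge and Jitomirskaya \cite{GJ24}, and were developed for analytic potentials and small hopping by Li, Wang, You and Zhou \cite{LWYZ26}. Our use of monotonicity is in the spirit of Mourre \cite{Mou81} and of Avila and Krikorian \cite{AK15}. The completeness argument follows Jitomirskaya and Kachkovskiy \cite{JK16}.

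\subsection{Main results}

Let $\T=\R/\Z$, $|n|=\max_i|n_i|$ and $\la n\ra=\max\{1,|n|\}$, and let $\|\cdot\|_\T$ be the distance to $\Z$. For $\tau\ge d$ and $\gamma>0$ we write $\om\in{\rm DC}_{\tau,\gamma}$ if $\|n\cdot\om\|_\T\ge\gamma|n|^{-\tau}$ for all $n\in\Z^d\setminus\{0\}$.

We begin with the potentials. Let $\sV$ be the set of functions
\begin{equation}\label{pot}
V=-\cot\pi h,\qquad h\in C^\infty(\R,\R),\quad h'>0,\quad h(x+1)=h(x)+1.
\end{equation}
Thus $V$ is smooth, has one simple pole per period, and $V'=\pi h'(1+V^2)>0$. We call $V$ \emph{analytic} if $h$ is real-analytic. Let $\cZ$ be the set of $x\in\R$ such that no $x-n\cdot\om$ is a pole.

The hopping is described by the kernels of \cite{BLS83,SW23}. A \emph{kernel} is a continuous function $A(x,n)$ on $\T\times\Z^d$. It acts on $\ell^2(\Z^d)$ by the matrices
\[
T_A(x)(n,l)=A(x-n\cdot\om,l-n).
\]
Products and adjoints of kernels are defined by $T_{AB}=T_AT_B$ and $T_{A^*}=T_A^*$. A function $a(x)$ is identified with the kernel $a(x)\delta_{n0}$. For $p\in\{1,\infty\}$ and $s\ge0$ put
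\[
A^\sharp(n)=\sup_x|A(x,n)|,\qquad \|A\|_{p,s}=\big\|\la n\ra^sA^\sharp(n)\big\|_{\ell^p}.
\]
Let $\sA^p_s$ be the space of kernels with $\|A\|_{p,s}<\infty$, and let $\sS^p_s$ consist of the smooth kernels all of whose $x$-derivatives lie in $\sA^p_s$. A kernel in $\sS^p_s$ is \emph{analytic} if it extends holomorphically to a strip $|\Im x|<r$ and its norm, with the supremum taken over that strip, is finite.

For $V\in\sV$, $\cM=\cM^*$ and $x\in\cZ$ we consider $H_x=T_V(x)+T_\cM(x)$, which is self-adjoint on the domain of $T_V(x)$. We assume that the family is monotone: for some $c_0>0$,
\begin{equation}\label{mono}
T_{V'}(x)+T_{\partial_x\cM}(x)\ge c_0\quad\text{on finitely supported vectors, for all }x\in\cZ.
\end{equation}
For the operator \eqref{model} we have $\partial_x\cM=0$, so \emph{condition \eqref{mono} holds for every $\ep\in\R$}, with $c_0=\inf V'$.

\subsubsection{Diagonalization}

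\begin{thm}\label{main}
Let $\om\in{\rm DC}_{\tau,\gamma}$, and suppose that
\begin{equation}\label{ps}
\text{either}\quad p=\infty,\ s>\tau,\qquad\text{or}\quad p=1,\ s\ge\tau.
\end{equation}
Let $V\in\sV$ and $\cM=\cM^*\in\sS^p_s$ satisfy \eqref{mono}. Then there are a unitary kernel $\cU\in\sS^p_{s-\tau}$ and a potential $\hat V\in\sV$ such that
\begin{equation}\label{diag}
T_\cU(x)H_xT_\cU(x)^*=T_{\hat V}(x)\qquad\text{for all }x\in\cZ.
\end{equation}
Moreover, $\cU\in\sS^1_\sigma$ for $0\le\sigma<s-\tau$, the difference $\hat V-V$ is smooth on $\T$, and $\hat V'\ge c_0$. If $V$ and $\cM$ are analytic, then so are $\cU$, $\hat V$ and $\hat V-V$.
\end{thm}

\begin{rem}
We compare this with \cite[Theorem 1.1]{SW23}. There $V$ belongs to the class $\mathscr P_R$ of $1$-periodic meromorphic functions on $|\Im z|<R$ with
\begin{equation}\label{PR}
|V(z)-V(z-a)|\ge|V|_R\|a\|_\T\quad(a\in\R),\qquad |V|_R>0.
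\end{equation}
The kernel $\cM$ is holomorphic, and $\sup_z\sum_n|\cM(z,n)|\la n\ra^s$ is small for some $s>\tau$. Up to sign, the real members of $\bigcup_R\mathscr P_R$ are exactly the analytic members of $\sV$ (Lemma \ref{class}). By Cauchy's estimates such an $\cM$ is an analytic member of $\sS^1_s$, and \eqref{mono} holds for $\pm H_x$ as soon as $\sup_z\sum_n|\cM(z,n)|<R|V|_R$. So in the self-adjoint case Theorem \ref{main} replaces the smallness condition by \eqref{mono}. It also reaches $s=\tau$ and loses exactly $\tau$ powers of decay. On the other hand, our strip of analyticity may be narrower than the strip $|\Im z|<R/2$ of \cite{SW23}, and $\cU$ is not claimed to be close to the identity. Self-adjointness is needed at large coupling, as Sarnak's example $V=e^{2\pi\ii z}$ shows \cite{Sar82}.
\end{rem}

\subsubsection{Localization and the IDS}

Let $\ell^2_q$ be the space with norm $\|\psi\|_q=\|\la n\ra^q\psi\|_{\ell^2}$. The IDS is $\kappa(E)=\int_\T(\delta_0,\mathbb P_{(-\infty,E]}(H_x)\delta_0)\,dx$, where $\mathbb P$ denotes the spectral projection.

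\begin{thm}\label{loc}
Under the assumptions of Theorem \ref{main} the following hold.
\begin{enumerate}
\item For every $x\in\cZ$, the spectrum of $H_x$ is $\R$ and is simple and pure point. There is an orthonormal eigenbasis with $|\varphi_m(n)|\le C\la n-m\ra^{-(s-\tau)}$, where $C$ does not depend on $x,m,n$.
\item $\sup_{x\in\cZ}\sup_{t\in\R}\|e^{-\ii tH_x}\|_{\ell^2_q\to\ell^2_q}<\infty$ for $0\le q<s-\tau$, and also for $q=s-\tau$ if $p=1$.
\item The IDS is $C^\infty$ and $0<\kappa'\le1/c_0$. It is real-analytic if $V$ and $\cM$ are analytic.
\end{enumerate}
\end{thm}

For exponentially decaying hopping we obtain Anderson localization, also for some Liouville frequencies. Put $\beta(\om)=\limsup_{|n|\to\infty}|n|^{-1}\log\|n\cdot\om\|_\T^{-1}$.

\begin{thm}\label{exp}
Let $V\in\sV$ be analytic, and let $\cM(x,n)=\phi(n)$, where $\phi(-n)=\overline{\phi(n)}$ and $\phi$ decays exponentially. There is $\beta_0=\beta_0(V,\phi)>0$ with the following property. If $1,\om_1,\dots,\om_d$ are rationally independent and $\beta(\om)<\beta_0$, then \eqref{diag} holds with an analytic $\hat V\in\sV$ and a unitary $\cU$ satisfying $\cU^\sharp(n)\le C_\sigma e^{-\sigma|n|}$ for every $\sigma<\beta_0-\beta(\om)$.
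\end{thm}

In particular, let $\Delta\psi(n)=\sum_{|j|_1=1}\psi(n+j)$. For analytic $V\in\sV$ and Diophantine $\om$, the operator $\ep\Delta+T_V(x)$ has uniform exponential localization for all $d$, all $\ep$ and all $x\in\cZ$.

\subsubsection{Optimality of the decay exponent}

\begin{thm}\label{sharp}
Let $\om$ be Diophantine, and let $s>0$ satisfy $\liminf_{|n|\to\infty}|n|^s\|n\cdot\om\|_\T<\infty$. There is a real even $\phi$ with $|\phi(n)|\le C\la n\ra^{-s}$ and $\sum_n|\phi(n)|\la n\ra^{s'}<\infty$ for all $s'<s$, such that \eqref{model} with $V=\tan\pi x$ has no eigenvalues for any $\ep\ne0$ and any $x\in\cZ$.
\end{thm}

Hence neither inequality in \eqref{ps} can be relaxed when the exponent $\tau$ is attained by $\om$. By Dirichlet's theorem, $s=d$ is always allowed in Theorem \ref{sharp}. So for almost every $\om$, the bound $|\phi(n)|\le C\la n\ra^{-s}$ guarantees localization if and only if $s>d$.

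\subsubsection{Bounded monotone potentials}

For small $\ep$, uniform localization also holds for bounded Lipschitz monotone potentials such as the sawtooth $v(x)=\{x\}$ \cite{CSZ24,KPS24,CSW26}. One might hope that Theorem \ref{main} extends to them. It does not.

\begin{thm}\label{bdd}
Let $d\ge3$. For almost every $\om$ there is $C_\om>0$ with the following property. Let $v:\T\to\R$ have bounded variation, let $|\ep|>C_\om\Var v$, and let $H_x=\ep\Delta+v(x-n\cdot\om)\delta_{nn'}$. Then for every $x\in\R$:
\begin{enumerate}
\item $\sup_{t\in\R}\|e^{-\ii tH_x}\delta_0\|_q=\infty$ for all $q>d/2$;
\item $H_x$ is not diagonalized by any unitary operator which, together with its inverse, is bounded on $\ell^1(\Z^d)$.
\end{enumerate}
\end{thm}

\begin{rem}
Thus, for $d\ge3$ and almost every $\om$, each bounded Lipschitz monotone potential undergoes a transition as $\ep$ grows, and no potential in $\sV$ does. We do not prove that continuous spectrum appears in Theorem \ref{bdd}. That question remains open here, as do bounded potentials for $d=2$ and unbounded monotone potentials outside $\sV$.
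\end{rem}

\subsection{Structure of the paper}
In \S2 we collect facts on kernels and on duality. The reduction to a scalar cocycle is carried out in \S3. Theorem \ref{main} is proved in \S4, Theorems \ref{loc} and \ref{exp} in \S5, Theorem \ref{sharp} in \S6, and Theorem \ref{bdd} in \S7. Two technical lemmas are proved in the appendix.

\section{Preliminaries}

\subsection{Tame property and inversion}
We have $\|T_A(x)\|\le\|A\|_{1,0}$ and $(AB)^\sharp\le A^\sharp*B^\sharp$. Therefore
\begin{equation}\label{tame}
\|AB\|_{p,s}\le C_s\big(\|A\|_{p,s}\|B\|_{1,0}+\|A\|_{1,0}\|B\|_{p,s}\big).
\end{equation}
So $\sA^p_s\cap\sA^1_\sigma$ is a Banach algebra, under an equivalent norm, for all $s,\sigma\ge0$.

Until the end of \S4 we assume that $p=1$, $s>0$ or that $p=\infty$, $s>d$. This follows from \eqref{ps}, and it makes $\sA^p_s$ itself a Banach algebra. A kernel $A$ is in $\sS^p_s$ (is analytic) exactly when $y\mapsto A(\cdot+y)$ is a smooth (real-analytic) map into $\sA^p_s$. Both classes are thus closed under products, adjoints and inversion in $\sA^p_s$.

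We need a Wiener lemma with polynomial bounds. Results of this type are known \cite{Sjo95,GK14}, and a proof is given in the appendix.

\begin{lem}\label{wiener}
There is $m=m(d,p,s)$ such that the following holds. If $\|A\|_{p,s}\le M$ and $\|T_A(x)^{-1}\|\le\Lambda$ for all $x$, where $\Lambda\ge1$, then $A$ is invertible in $\sA^p_s$ and $\|A^{-1}\|_{p,s}\le C\Lambda^m$, with $C=C(d,p,s,M)$.
\end{lem}

\begin{lem}\label{powers}
If $\|A\|_{p,s}\le M$ and $\|T_A(x)\|\le r$ for all $x$, where $\frac12\le r\le1$, then $\|A^t\|_{p,s}\le Ct^mr^t$ for all integers $t\ge1$.
\end{lem}

\begin{proof}
On the circle $|\zeta|=r(1+1/t)$ we have $\|(\zeta-T_A(x))^{-1}\|\le2t$. Apply Lemma \ref{wiener} in the formula $A^t=\frac1{2\pi\ii}\oint\zeta^t(\zeta-A)^{-1}d\zeta$.
\end{proof}

Let $\sB^p_s$ be the algebra of functions $\sum_na(n)e^{2\pi\ii n\cdot\theta}$ on $\T^d$ with norm $\|\la n\ra^sa\|_{\ell^p}$. Let $\sF$ be the algebra of smooth maps $\T\to\sB^p_s$, written as functions of $(\lambda,\theta)\in\T\times\T^d$. When the kernels under discussion are analytic, $\sF$ denotes the real-analytic maps instead.

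\begin{lem}\label{log}
If $a\in\sF$ and $a=e^b$ with $b$ continuous on $\T\times\T^d$, then $b\in\sF$. In particular, real powers of positive members of $\sF$ belong to $\sF$.
\end{lem}

\begin{proof}
By Lemma \ref{wiener} for $x$-independent kernels, the spectrum of an element of $\sB^p_s$ is its range. Choose a trigonometric polynomial $b_0$ with $|b-b_0|<1$. Then $ae^{-b_0}$ takes values in the right half-plane, and $b=b_0+\log(ae^{-b_0})$. The logarithm given by the functional calculus is a holomorphic map on an open subset of $\sB^p_s$, so $b\in\sF$.
\end{proof}

\subsection{Aubry duality}
For $A\in\sA^p_s$ and $k\in\Z$ define
\[
A[k](\theta)=\sum_{n\in\Z^d}e^{2\pi\ii n\cdot\theta}\int_\T A(x,n)e^{-2\pi\ii kx}dx.
\]
Its norm in $\sB^p_s$, denoted by $\|A[k]\|$, is at most $\|A\|_{p,s}$. We have $(\partial_xA)[k]=2\pi\ii kA[k]$. For $A,B\in\sS^p_s$, direct computation gives
\[
(AB)[k](\theta)=\sum_lA[k-l](\theta-l\om)B[l](\theta),\qquad A^*[k](\theta)=\overline{A[-k](\theta-k\om)}.
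\]
Hence, for each $\theta$, the matrices
\[
\widetilde A(\theta)(k,l)=A[k-l](\theta-l\om),\qquad k,l\in\Z,
\]
form a $*$-representation of $\sS^p_s$ on $\ell^2(\Z)$. They decay off the diagonal faster than any power, and
\begin{equation}\label{cov}
\widetilde A(\theta)(k+1,l+1)=\widetilde A(\theta-\om)(k,l).
\end{equation}

\section{Reduction to a scalar cocycle}

In this section $\om\in\R^d$ is arbitrary. A \emph{monotone path} is a family of unitary kernels $F_\mu\in\sS^p_s$, $0\le\mu\le1$, with three properties:
\begin{itemize}
\item each $\partial_x^jF_\mu$ depends continuously on $\mu$ in $\sA^p_s$;
\item $F_0=e^{2\pi\ii h}$, with $h$ as in \eqref{pot};
\item for some $c_1>0$ and all $\mu,x$, the self-adjoint kernel $\Gamma_\mu=-\ii F_\mu^*\partial_xF_\mu$ satisfies $T_{\Gamma_\mu}(x)\ge c_1$.
\end{itemize}
We omit $\mu$ when no confusion can arise.

\subsection{Estimates on the powers}
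The next lemma expresses the one-way transport in the dual lattice.

\begin{lem}\label{decay}
For every $N$ there are $C_N,m_N$ such that, for all $\mu$ and all integers $t\ge0$,
\begin{align}
\|F^t[k]\|&\le C_N\la t\ra^{-N}\la k\ra^{m_N}&&(k\in\Z),\label{d1}\\
\|F^t[k]\|&\le C_N\la t\ra^{-N}\la k\ra^{-N}&&(k\le0).\label{d2}
\end{align}
If $F$ is analytic, then $\|F^t[k]\|\le Ce^{C|k|-ct}$ for some $C,c>0$.
\end{lem}

\begin{proof}
Fix $j\ge2$ and put $G_\rho=\sum_{l<j}(\ii\rho)^l\partial_x^lF/l!$ for $\rho\ge0$. Then $G_\rho=F(1-\rho\Gamma)+O(\rho^2)$ in $\sA^p_s$. For small $\rho$ this gives $\|T_{G_\rho}(x)\|\le1-c_1\rho/2$, and by Lemma \ref{powers},
\[
\|G_\rho^t\|_{p,s}\le Ct^me^{-c_1\rho t/2}\qquad(t\ge1).
\]
Since $(\partial_\rho-\ii\partial_x)G_\rho=O(\rho^{j-1})$, the Leibniz rule yields
\[
\|(\partial_\rho-\ii\partial_x)G_\rho^t\|_{p,s}\le C_j\rho^{j-1}t^{2m+1}.
\]
We also have
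\[
\frac{d}{d\rho}\big(e^{2\pi k\rho}G_\rho^t[k]\big)=e^{2\pi k\rho}\big((\partial_\rho-\ii\partial_x)G_\rho^t\big)[k].
\]
Let $t$ be large and $k\le\sqrt t$. Integrating from $\rho=0$ to $\rho=t^{-1/2}$, we get
\[
\|F^t[k]\|\le C_j\big(t^me^{-c_1\sqrt t/2}+t^{2m+1-j/2}\big).
\]
As $j$ is arbitrary,
\begin{equation}\label{d3}
\|F^t[k]\|\le C_N\la t\ra^{-N}\qquad\text{for all }N\text{ and }k\le\sqrt t.
\end{equation}
For $k>\sqrt t\ge1$ we use $\|F^t[k]\|\le Ct^m\le Ct^{-N}k^{2m+2N}$. This proves \eqref{d1}.

By Lemma \ref{powers} and the Leibniz rule, $\|\partial_x^jF^t\|_{p,s}\le C_j\la t\ra^{j+(j+1)m}$. Hence $\|F^t[k]\|\le C_j\la k\ra^{-j}\la t\ra^{j+(j+1)m}$. The geometric mean of this bound and \eqref{d3} gives \eqref{d2}.

If $F$ is analytic, take $G_\rho=F(\cdot+\ii\rho)$ with a small fixed $\rho>0$. Then $F^t[k]=e^{2\pi k\rho}G_\rho^t[k]$, and Lemma \ref{powers} gives the last assertion.
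\end{proof}

\subsection{The reduction theorem}
Since $F^{-t}=(F^t)^*$, the bound \eqref{d1} holds for negative $t$ as well. We may therefore define
\begin{equation}\label{Pi}
\Pi(\lambda,\theta)(k,l)=\sum_{t\in\Z}e^{-2\pi\ii t\lambda}\,\widetilde F(\theta)^t(k,l).
\end{equation}
Each entry belongs to $\sF$ and is continuous in $(\mu,\lambda,\theta)$, and $|\Pi(k,l)|\le C\la k-l\ra^{m_2}$. For finitely supported $\xi$, the continuous function $\lambda\mapsto\xi^*\Pi\xi$ is the density of a spectral measure of the unitary operator $\widetilde F(\theta)$. So $\Pi$ is positive semidefinite. It satisfies \eqref{cov}, and shifting $t$ in \eqref{Pi} gives
\begin{equation}\label{eig}
\widetilde F\,\Pi=e^{2\pi\ii\lambda}\Pi.
\end{equation}

\begin{lem}\label{rank}
There is a nowhere vanishing vector $v=(v_k)_{k\in\Z}$, with entries continuous on $[0,1]\times\T\times\T^d$, such that $\Pi=vv^*$. For $\mu=0$ it is given by $v_k=\sqrt{y'(\lambda)}\,e^{-2\pi\ii ky(\lambda)}$, where $y=h^{-1}$.
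\end{lem}

\begin{proof}
Let $P$ be the projection of $\ell^2(\Z)$ onto $\{k\ge0\}$, and put
\[
J=\widetilde F^*P\widetilde F-P=\widetilde F^*[P,\widetilde F].
\]
The entry $[P,\widetilde F](k,l)$ vanishes unless $|k-l|=|k|+|l|$. Hence $|J(k,l)|\le C_N\la k\ra^{-N}\la l\ra^{-N}$ for all $N$. By \eqref{d1} and \eqref{d2}, the operators $(1-P)\widetilde F^T$ and $P\widetilde F^{-T}$ tend strongly to zero as $T\to+\infty$. Thus
\[
\sum_{t=-T}^{T-1}\widetilde F^{-t}J\widetilde F^t=\widetilde F^{-T}P\widetilde F^T-\widetilde F^TP\widetilde F^{-T}\longrightarrow1\quad\text{strongly}.
\]
It follows that
\begin{equation}\label{idem}
\Pi J\Pi=\sum_{r\in\Z}e^{-2\pi\ii r\lambda}\sum_{t\in\Z}\widetilde F^{r-t}J\widetilde F^t=\sum_{r\in\Z}e^{-2\pi\ii r\lambda}\widetilde F^r=\Pi.
\end{equation}
All sums here converge absolutely entry by entry, by \eqref{d1} and the decay of $J$.

Let $\Omega$ be multiplication by $\la k\ra^{-m_2-1}$. The operators $\Pi_\Omega=\Omega\Pi\Omega$ and $J_\Omega=\Omega^{-1}J\Omega^{-1}$ are Hilbert--Schmidt. By dominated convergence they are norm continuous in $(\mu,\lambda,\theta)$. By \eqref{idem}, $Q=\Pi_\Omega J_\Omega$ is a compact idempotent with the same range as $\Pi_\Omega$. Its rank is therefore finite and constant.

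For $\mu=0$ we have
\[
F^t[k]=\int_\T e^{2\pi\ii(th(x)-kx)}dx=\int_\T e^{2\pi\ii t\lambda}e^{-2\pi\ii ky(\lambda)}y'(\lambda)\,d\lambda.
\]
So $\Pi=vv^*$ with $v$ as stated, and the rank is one for all parameters.

Finally, choose $0=\mu_0<\dots<\mu_r=1$ such that $\|Q_\mu-Q_{\mu_i}\|<1$ for $\mu\in[\mu_i,\mu_{i+1}]$ and all $(\lambda,\theta)$. Then $Q_\mu$ is injective on the range of $Q_{\mu_i}$. Applying $Q_\mu$ and normalizing on each interval in turn, we extend the section $\Omega v/\|\Omega v\|$ from $\mu=0$ to a continuous unit section $\varsigma$ of the range of $\Pi_\Omega$. Put $v=\|\Pi_\Omega\|^{1/2}\Omega^{-1}\varsigma$.
\end{proof}

\begin{thm}\label{red}
Let $F=F_1$ be the endpoint of a monotone path. There are $u_k\in\sF$ $(k\in\Z)$ and a real $f\in\sF$ such that, for all $(\lambda,\theta)$, the vector $u=(u_k)$ is nonzero and polynomially bounded, and
\begin{gather}
\widetilde F(\theta)u(\lambda,\theta)=e^{2\pi\ii\lambda}u(\lambda,\theta),\label{r1}\\
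u_{k+1}(\lambda,\theta)=e^{-2\pi\ii(\lambda+f(\lambda,\theta))}u_k(\lambda,\theta-\om).\label{r2}
\end{gather}
\end{thm}

\begin{proof}
We suppress $\lambda$. By \eqref{cov}, the vectors $(v_{k+1}(\theta))_k$ and $(v_k(\theta-\om))_k$ define the same rank one matrix. So $v_{k+1}(\theta)=\mathfrak c_0(\theta)v_k(\theta-\om)$, where $\mathfrak c_0$ is continuous and unimodular on $[0,1]\times\T\times\T^d$. For $\mu=0$ we have $\mathfrak c_0=e^{-2\pi\ii y(\lambda)}$, and $y(\lambda)-\lambda$ is periodic. By homotopy, $e^{2\pi\ii\lambda}\mathfrak c_0$ has a continuous logarithm on $\T\times\T^d$ for $\mu=1$ as well.

Now let $\mu=1$. By compactness there is $L$ with $\sum_{|k|\le L}|v_k|^2>0$ everywhere. Approximate $v_k$, $|k|\le L$, by trigonometric polynomials $\xi_k(\lambda,\theta)$ so closely that $a=\sum_{|k|\le L}\bar v_k\xi_k$ has positive real part. Put $\xi_k=0$ for $|k|>L$, and define
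\begin{equation}\label{uc}
u=\frac{\Pi\xi}{(\xi^*\Pi\xi)^{1/2}},\qquad
\mathfrak c(\theta)=\frac{\sum_{|k|\le L}u_{k+1}(\theta)\overline{u_k(\theta-\om)}}{\sum_{|k|\le L}|u_k(\theta-\om)|^2}.
\end{equation}
By Lemma \ref{log}, $u_k$ and $\mathfrak c$ belong to $\sF$. Equation \eqref{r1} follows from \eqref{eig}.

Since $u=va/|a|$, we have $u_{k+1}(\theta)=\mathfrak c(\theta)u_k(\theta-\om)$. Moreover, $\mathfrak c/\mathfrak c_0$ is the quotient of the values of $a/|a|$ at $\theta$ and at $\theta-\om$. As $\Re a>0$, the unimodular function $e^{2\pi\ii\lambda}\mathfrak c$ has a continuous logarithm $-2\pi\ii f$. By Lemma \ref{log}, $f\in\sF$.
\end{proof}

\section{Proof of Theorem \ref{main}}

\subsection{Monotone unitary kernels}

\begin{thm}\label{unit}
Let $\om\in{\rm DC}_{\tau,\gamma}$, assume \eqref{ps}, and let $F$ be the endpoint of a monotone path in $\sS^p_s$. There are $\hat h$ as in \eqref{pot} and a unitary kernel $\cU$, lying in $\sS^p_{s-\tau}$ and in $\sS^1_\sigma$ for $0\le\sigma<s-\tau$, such that $\cU F\cU^*=e^{2\pi\ii\hat h}$. The eigenvectors $\varphi_m=T_\cU(x)^*\delta_m$ of $T_F(x)$ satisfy
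\begin{equation}\label{HF}
2\pi\hat h'(x-m\cdot\om)=(\varphi_m,T_\Gamma(x)\varphi_m).
\end{equation}
If $F$ is analytic, so are $\cU$ and $\hat h$.
\end{thm}

\begin{proof}
\textbf{Step 1. The cohomological equation.} Take $u$ and $f$ from Theorem \ref{red}. Let $f_n(\lambda)$ be the Fourier coefficients of $f$ in $\theta$, and put
\[
X(\lambda)=\lambda+f_0(\lambda),\qquad g(\lambda,\theta)=\sum_{n\ne0}\frac{f_n(\lambda)}{1-e^{-2\pi\ii n\cdot\om}}e^{2\pi\ii n\cdot\theta}.
\]
The linear map $f\mapsto g$ is bounded from $\sB^p_s$ to $\sB^p_{s-\tau}$.

If $p=\infty$, it is also bounded into $\sB^1_\sigma$ for $\sigma<s-\tau$. Indeed, as in \cite{Rus75}, the points $n\cdot\om$ with $|n|\le N$ are $\gamma(2N)^{-\tau}$-separated in $\T$. Hence
\[
\sum_{0<|n|\le N}\|n\cdot\om\|_\T^{-1}\le CN^\tau\log2N,
\]
and we sum over dyadic $N$.

Let $\sB'=\sB^1_{s-\tau}$ if $p=1$, and $\sB'=\sB^\infty_{s-\tau}\cap\sB^1_\sigma$ if $p=\infty$. This is a Banach algebra by \eqref{tame}, and it contains $\sB^p_s$. So $\Phi=e^{2\pi\ii g}u_0$ is a smooth map from $\T$ to $\sB'$.

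\textbf{Step 2. Eigenvectors.} We have $g(\theta)-g(\theta-\om)=f(\theta)-f_0$. So \eqref{r2} gives
\[
e^{2\pi\ii g(\theta)}u_k(\theta)=e^{-2\pi\ii kX}\Phi(\theta-k\om)\qquad(k\in\Z).
\]
In particular, $\Phi(\lambda,\cdot)\not\equiv0$. The row $k=0$ of \eqref{r1} now reads
\[
\sum_lF[-l](\theta-l\om)\,e^{-2\pi\ii lX}\,\Phi(\theta-l\om)=e^{2\pi\ii\lambda}\Phi(\theta).
\]
Write $\Phi(\lambda,\theta)=\sum_n\psi_\lambda(n)e^{-2\pi\ii n\cdot\theta}$ and compare the coefficients of $e^{-2\pi\ii j\cdot\theta}$. This gives $\sum_nF(X-j\cdot\om,n-j)\psi_\lambda(n)=e^{2\pi\ii\lambda}\psi_\lambda(j)$, that is,
\begin{equation}\label{ev}
T_F(X(\lambda))\psi_\lambda=e^{2\pi\ii\lambda}\psi_\lambda.
\end{equation}
Normalize $\psi_\lambda$ in $\ell^2$. Differentiate \eqref{ev} in $\lambda$ and pair the result with $T_F(X)\psi_\lambda$. The terms containing $\partial_\lambda\psi_\lambda$ cancel, and we obtain
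\begin{equation}\label{HF2}
X'(\lambda)\,(\psi_\lambda,T_\Gamma(X)\psi_\lambda)=2\pi.
\end{equation}
Hence $X'>0$. Since $X(\lambda+1)=X(\lambda)+1$, the inverse $\hat h=X^{-1}$ is as in \eqref{pot}.

\textbf{Step 3. Completeness.} Put $\cU(x,n)=\overline{\psi_{\hat h(x)}(n)}$. This kernel has the stated regularity. For the $\ell^1$ norms we use $\sup_\T|a|\le\int_\T(|a|+|a'|)$ to move the supremum over $x$ inside the sum. In the analytic case all the maps above are real-analytic.

By \eqref{ev}, the vector
\[
\varphi_m=T_\cU(x)^*\delta_m=\psi_{\hat h(x-m\cdot\om)}(\cdot-m)
\]
is a unit eigenvector of $T_F(x)$ with eigenvalue $e^{2\pi\ii\hat h(x-m\cdot\om)}$. These eigenvalues are distinct, so the $\varphi_m$ are orthonormal. Thus $\cU\cU^*=1$, and $T_{\cU^*\cU}(x)$ is an orthogonal projection. Its diagonal entry
\[
(\cU^*\cU)(x,0)=\sum_m|\cU(x-m\cdot\om,-m)|^2
\]
is continuous, is at most $1$, and has integral $\int_\T\|\psi_{\hat h(x)}\|^2dx=1$. So it equals $1$ for every $x$. All diagonal entries of the projection are then $1$, and $\cU^*\cU=1$. Finally, \eqref{HF} follows from \eqref{HF2}.
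\end{proof}

\begin{rem}
Theorem \ref{unit} applies directly to the Floquet operator $F=e^{-\ii K}e^{2\pi\ii h}$ of a kicked rotor, where $K\in\sB^p_s$ is a real kick of any strength. Indeed, the path $F_\mu=e^{-\ii\mu K}e^{2\pi\ii h}$ has $\Gamma_\mu=2\pi h'$.
\end{rem}

\subsection{The Cayley transform}
Let $V=-\cot\pi h$ and $\cM$ be as in Theorem \ref{main}. The functions
\[
w=\frac{V-\ii}{V+\ii}=e^{2\pi\ii h},\qquad b=\frac1{V+\ii}=\frac{1-w}{2\ii}
\]
are smooth on $\T$, and $|b|^2V'=\pi h'$. For $0\le\mu\le1$ put
\[
K_+=1+\mu\cM b,\qquad K_-=w+\mu\cM b.
\]

\begin{lem}\label{cayley}
The kernels $F_\mu=K_-K_+^{-1}=1-2\ii bK_+^{-1}$ form a monotone path. For $x\in\cZ$,
\begin{equation}\label{cay}
T_{F_1}(x)=(H_x-\ii)(H_x+\ii)^{-1},\qquad T_{\Gamma_1}(x)\ge2c_0(H_x^2+1)^{-1}.
\end{equation}
If $V$ and $\cM$ are analytic, so is $F_\mu$.
\end{lem}

\begin{proof}
We identify kernels with the corresponding operators at $x\in\cZ$, and write $H=V+\mu\cM$. Then $K_\pm=(H\pm\ii)b$, and $b$ maps $\ell^2$ bijectively onto the domain of $H$. Hence
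\[
K_+^{-1}=1-\mu\cM(H+\ii)^{-1},\qquad \|K_+^{-1}\|\le1+\|\cM\|_{1,0}.
\]
Since $\cZ$ is dense, this bound extends to all $x$ by continuity. By Lemma \ref{wiener}, $K_+^{-1}\in\sS^p_s$, and it depends continuously on $\mu$. So $F_\mu$ is the Cayley transform of $H$. It is unitary, and $F_0=w$.

Put $Y=\mu\cM b$. Using $\bar w-1=2\ii\bar b$ and $w'=-2\ii b'$, we find
\[
K_-^*K_-'-K_+^*K_+'=\bar ww'+(\bar w-1)Y'+Y^*w'=2\pi\ii h'+2\ii\mu\,\bar b\cM'b.
\]
Since $F^*F'=(K_+^{-1})^*(K_-^*K_-'-K_+^*K_+')K_+^{-1}$, this gives
\begin{equation}\label{Gamma}
\Gamma_\mu=2(K_+^{-1})^*\,\bar b\,(V'+\mu\cM')\,b\,K_+^{-1},
\end{equation}
where the middle factor $\bar b(V'+\mu\cM')b=\pi h'+\mu\bar b\cM'b$ is bounded.

By \eqref{mono} and convexity, $V'+\mu\cM'\ge\min\{c_0,\inf V'\}>0$. We also have $V'+\mu\cM'\ge V'-\|\cM'\|_{1,0}$. A convex combination of these two bounds gives $V'+\mu\cM'\ge cV'$ with $c>0$. So the middle factor in \eqref{Gamma} is at least $c\pi h'$, and $\Gamma_\mu\ge c_1>0$. This extends to all $x$ by continuity. The inequality in \eqref{cay} follows from \eqref{Gamma}, \eqref{mono} and $bK_+^{-1}=(H+\ii)^{-1}$.
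\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Apply Theorem \ref{unit} to $F=F_1$. Let $x_0$ be the pole of $V$. Since $b(x_0)=0$, we have $T_F(x_0)^*\delta_0=\delta_0$. The eigenvalues of $T_F(x_0)$ are simple. So $\delta_0$ is a multiple of some $\varphi_m$, and $\hat h(x_0-m\cdot\om)\in\Z$.

Replace $\cU(x,n)$ by $\cU(x-m\cdot\om,n-m)$ and $\hat h(x)$ by $\hat h(x-m\cdot\om)$. This only relabels the eigenvectors, and it makes $m=0$. Now $\hat V=-\cot\pi\hat h\in\sV$ has the same pole as $V$, and $(\hat V-\ii)/(\hat V+\ii)=e^{2\pi\ii\hat h}$. A self-adjoint operator is determined by its Cayley transform, so \eqref{diag} follows from \eqref{cay}.

For $x\in\cZ$, the equation $H_x\varphi_0=\hat V(x)\varphi_0$ at the origin reads
\[
\big(\hat V(x)-V(x)\big)\overline{\cU(x,0)}=\sum_n\cM(x,n)\overline{\cU(x,n)}.
\]
Since $|\cU(x_0,0)|=1$, the function $\hat V-V$ is smooth across $x_0$, and analytic in the analytic case. Finally, \eqref{HF} and \eqref{cay} give $\pi\hat h'\ge c_0(1+\hat V^2)^{-1}$ on $\cZ$, which means that $\hat V'\ge c_0$.
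\end{proof}

\section{Proofs of Theorems \ref{loc} and \ref{exp}}

\begin{proof}[Proof of Theorem \ref{loc}]
The vectors $\varphi_m=T_\cU(x)^*\delta_m$ form an orthonormal eigenbasis with $|\varphi_m(n)|\le\cU^\sharp(n-m)$. Their eigenvalues $\hat V(x-m\cdot\om)$ are distinct and dense in $\R$. This proves (1).

For the stated $q$ we have $\cU\in\sA^1_q$. By Young's inequality, $T_\cU(x)$ and its adjoint are bounded on $\ell^2_q$, uniformly in $x$. Since $e^{-\ii tT_{\hat V}(x)}$ is an isometry of $\ell^2_q$, (2) follows.

Finally,
\[
\kappa(E)=\sum_m\int_\T|\cU(x-m\cdot\om,-m)|^2\mathbf 1_{\{\hat V(x-m\cdot\om)\le E\}}dx={\rm mes}\{x\in\T:\hat V(x)\le E\}.
\]
So $\kappa$ is the inverse function of $\hat V$ up to an additive constant, and (3) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{exp}]
Work with $p=s=1$. Lemma \ref{cayley} and \S3 apply to every $\om\in\R^d$, and the constants in Lemmas \ref{wiener}, \ref{powers} and \ref{decay} do not depend on $\om$. We show that $u_0$ and $f$ extend holomorphically to a complex neighborhood of $\T\times\T^d$ that is independent of $\om$.

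For real $z,y$ put $A^{z,y}(x,n)=A(x+z,n)e^{2\pi\ii n\cdot y}$. This operation is multiplicative, and $A^{z,y}[k](\theta)=e^{2\pi\ii kz}A[k](\theta+y)$. The maps $(z,y)\mapsto K_\pm^{z,y}\in\sA^1_1$ extend holomorphically and boundedly to a complex neighborhood of the origin, uniformly in $\om$. By a Neumann series, so does $F^{z,y}$. Choosing first $\rho>0$ and then $\eta>0$ small, we get
\[
\|T_{F^{\ii\rho,y}}(x)\|\le1-c_1\rho/4\qquad\text{for complex }|y|\le\eta.
\]
By Lemma \ref{powers}, $F^t[k]$ extends holomorphically to $|\Im\theta|<\eta$ and is bounded there by $Ce^{C|k|-c|t|}$. Hence each entry of $\Pi$ is holomorphic and bounded on a complex neighborhood of $\T\times\T^d$, uniformly in $\om$.

Next, the operators $T_{K_\pm}(x)$ are strongly continuous in $\om$, and $T_{K_+}(x)^{-1}$ is uniformly bounded. So each $F^t(x,n)$ is continuous in $\om$. By the uniform bounds, each entry of $\Pi$ is continuous in $\om$, uniformly in $(\lambda,\theta)$.

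Consequently, the $L$ and $\xi$ chosen in the proof of Theorem \ref{red} for one frequency serve for all nearby frequencies. The denominators in \eqref{uc} stay bounded below, and $\mathfrak c$ stays in the same homotopy class. So the formulas \eqref{uc} extend $u_0$ and $f$ to a complex neighborhood whose width is locally uniform in $\om$. Everything is $\Z^d$-periodic in $\om$. By compactness there is $\beta_0>0$, independent of $\om$, such that the $n$-th Fourier coefficients of $u_0(\lambda,\cdot)$ and $f(\lambda,\cdot)$ are $O(e^{-\beta_0|n|})$ for $\lambda$ in a strip.

Let $0<\sigma<\beta_0-\beta(\om)$. Then $g$ and $u_0$ are real-analytic maps into the Banach algebra with norm $\sum_n|a(n)|e^{\sigma|n|}$. Taking this algebra as $\sB'$, the rest of \S4 applies without change.
\end{proof}

\section{Proof of Theorem \ref{sharp}}

We use a lacunary series, as in the classical constructions of non-coboundaries. Write $S_kG(\theta)=\sum_{0\le l<k}G(\theta-l\om)$, and let $[G]$ be the mean of $G$. The symbol of $\phi$ will be
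\[
W(\theta)=\sum_{j\ge1}a_j\cos2\pi n_j\cdot\theta,\qquad a_j=\|n_j\cdot\om\|_\T\le C|n_j|^{-s},\qquad|n_{j+1}|\ge2|n_j|.
\]
The bounds on $\phi$ are then clear.

Suppose that $H_x\psi=E\psi$ with $\psi\ne0$. Put $A=\ep T_\phi-E$ and $\chi=(1+\ii A)\psi\neq0$. Since $(1\pm\ii T_V(x))\psi=(1\mp\ii A)\psi$, the function $\hat\chi(\theta)=\sum_n\chi(n)e^{2\pi\ii n\cdot\theta}$ satisfies
\[
e^{2\pi\ii x}\hat\chi(\theta-\om)=e^{-2\ii G(\theta)}\hat\chi(\theta),\qquad G=\arctan(\ep W-E).
\]
By ergodicity $|\hat\chi|$ is constant. Iterating the equation, we obtain
\begin{equation}\label{rigid}
\Big|\int_{\T^d}e^{2\ii S_kG}d\theta\Big|\to1\qquad\text{whenever }k\om\to0\text{ in }\T^d.
\end{equation}
We choose the $n_j$ so that \eqref{rigid} fails for all $\ep\neq0$ and all $E$.

Suppose that $n_1,\dots,n_{j-1}$ have been chosen, and let $W_j$ be the sum of the first $j-1$ terms of $W$. For $|\ep|,|E|\le j$ consider
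\[
G_j=\arctan(\ep W_j-E),\qquad B_j=\frac{\ep}{1+(\ep W_j-E)^2}.
\]
These functions are bounded in $C^\infty$, and $\om$ is Diophantine. So they differ from their means by coboundaries of functions that are bounded in $C^1$. Also, the returns of $k\om$ to any neighborhood of $0$ have bounded gaps. Hence there is $M_j\ge1$ such that, for all these $\ep,E$:
\begin{itemize}
\item $|S_kB_j-k[B_j]|\le M_j$ for all $k$;
\item every interval of length $M_j$ in $[0,\infty)$ contains an integer $k$, independent of $\ep,E$, with ${\rm dist}(k\om,\Z^d)<1/j$ and $|S_kG_j-k[G_j]|<1/j$.
\end{itemize}
Choose $n_j$ with $a_j\le1/(jM_j)$ and, if $j\ge2$, with $a_j\le a_{j-1}/j$. Let $k_j$ be an integer as in the second item with $|k_j-1/(2a_j)|\le M_j$. Then $k_ja_j\to1/2$.

Now fix $\ep\ne0$ and $E$. By Taylor's formula, $G=G_j+a_jB_j\cos2\pi n_j\cdot\theta+o(a_j)$ uniformly in $\theta$. Summation by parts shows that replacing $B_j$ by $[B_j]$ changes $S_{k_j}G$ by $O(a_jM_j)=o(1)$. Summing the remaining geometric series, we get
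\[
S_{k_j}G(\theta)=k_j[G_j]+\frac{B}{\pi}\cos(2\pi n_j\cdot\theta+\vartheta_j)+o(1),
\]
where $\vartheta_j\in\R$ and $B=\lim_j[B_j]\ne0$. Therefore
\[
\Big|\int_{\T^d}e^{2\ii S_{k_j}G}d\theta\Big|\to\Big|\int_0^1e^{(2\ii B/\pi)\cos2\pi y}dy\Big|<1.
\]
This contradicts \eqref{rigid}.\qed

\section{Proof of Theorem \ref{bdd}}

We construct a generalized ground state that is bounded above and below. For regular quasi-periodic potentials such ground states go back to Kozlov \cite{Koz83}. Here we use instead the vanishing discount approximation familiar from homogenization, together with a bound on the total variation.

Dividing by $-\ep$ and adding a constant, we may assume that $H_x=2d-\Delta+v(x-n\cdot\om)\delta_{nn'}$ and that $\Var v$ is small. For $d\ge3$, the Borel--Cantelli lemma shows that almost every $\om$ satisfies
\begin{equation}\label{sim}
{\rm dist}(k\om,\Z^d)\ge c_\om|k|^{-2/5}\qquad(k\in\Z\setminus\{0\}).
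\end{equation}
This is the only assumption on $\om$ that we use.

\subsection{Two auxiliary facts}

\begin{lem}\label{dense}
Let $\nu=9/4$. For large $L$, every arc in $\T$ of length $L^{-\nu}$ contains a point $n\cdot\om$ with $|n|\le L$.
\end{lem}

\begin{proof}
Take a bump function $\chi\ge0$ supported in the arc, with Fourier coefficients $\hat\chi_0=1$ and $|\hat\chi_k|\le C_N\la L^{-\nu}k\ra^{-N}$. Let $p_n$ be probability weights proportional to $\Psi(n/L)$, where $\Psi\ge0$ is a fixed smooth bump supported in $[-1,1]^d$. By Poisson summation, $\hat p(\theta)=\sum_np_ne^{2\pi\ii n\cdot\theta}$ satisfies $|\hat p(\theta)|\le C_N(L\,{\rm dist}(\theta,\Z^d))^{-N}$. Now
\[
\sum_np_n\chi(n\cdot\om)=1+\sum_{k\ne0}\hat\chi_k\hat p(k\om).
\]
The terms with $|k|\le L^{7/3}$ sum to $o(1)$ by \eqref{sim}. The others sum to $o(1)$ by the decay of $\hat\chi_k$. So the left side is positive for large $L$.
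\end{proof}

We also use the discrete Nash continuity estimate \cite{SZ97} (see also \cite{Del99}). Let $\mathcal Lr(n)=\sum_{|m-n|_1=1}a_{nm}(r(m)-r(n))$, where $a_{nm}=a_{mn}\in[1,e^2]$. There are $C,\alpha>0$, depending only on $d$, such that
\begin{equation}\label{nash}
|e^{t\mathcal L}r(n)-e^{t\mathcal L}r(m)|\le C\big(|n-m|/\sqrt t\big)^\alpha\|r\|_\infty\qquad(t\ge1).
\end{equation}

\subsection{The ground state}
For $w\in C(\T,\R)$ put
\[
\mathcal N(w)(x)=\sum_{|j|_1=1}\big(e^{w(x+j\cdot\om)-w(x)}-1\big).
\]

\begin{lem}\label{corr}
There are $\eta_0,\lambda_0>0$, depending only on $\om$, such that the following holds. If $v$ is continuous, $\Var v\le\lambda_0$ and $0<\eta\le\eta_0$, then the equation
\begin{equation}\label{disc}
\mathcal N(w)=\eta w+v
\end{equation}
has a solution $w_\eta\in C(\T,\R)$ with $\eta\|w_\eta\|_\infty\le\|v\|_\infty$ and $\osc w_\eta\le1$.
\end{lem}

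\begin{proof}
\textbf{Step 1. Existence.} For small $\delta>0$, the map $w\mapsto w+\delta(\mathcal N(w)-\eta w-v)$ is order preserving on the ball $\|w\|_\infty\le\|v\|_\infty/\eta$. It maps this ball into itself and is a contraction with ratio $1-\delta\eta$. Let $w_\eta$ be its fixed point. Evaluating \eqref{disc} at the extrema of $w_\eta$ gives $\osc w_\eta\le\eta^{-1}\Var v$.

Let $g,\tilde g$ be positive multiples of $e^w,e^{\tilde w}$, and let $r=\tilde g/g$. We will use the identity
\begin{equation}\label{id}
\mathcal L_gr(x):=\sum_{|j|_1=1}g(x)g(x+j\cdot\om)\big(r(x+j\cdot\om)-r(x)\big)=g\tilde g\,\big(\mathcal N(\tilde w)-\mathcal N(w)\big)(x).
\end{equation}
Take $w=w_\eta$ and $\tilde w=w_{\eta'}$. Then \eqref{id} shows that $\eta'w_{\eta'}-\eta w_\eta$ is nonpositive at a maximum of $w_{\eta'}-w_\eta$ and nonnegative at a minimum. It follows that $\eta\|w_{\eta'}-w_\eta\|_\infty\le|\eta-\eta'|\,\|w_{\eta'}\|_\infty$. So $w_\eta$ is continuous in $\eta$.

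\textbf{Step 2. Variation.} Suppose that $\osc w_\eta\le1$. Apply \eqref{id} with $w=w_\eta$ and $\tilde w=w_\eta(\cdot+y)$, multiply by ${\rm sgn}(\tilde w-w)$, and integrate over $\T$. This sign is a nondecreasing function of $r$, so the left side is nonpositive after symmetrization. Hence
\[
\eta\int_\T g\tilde g\,|\tilde w-w|\le\int_\T g\tilde g\,|v(\cdot+y)-v|.
\]
Dividing by $|y|$ and letting $y\to0$, we obtain
\begin{equation}\label{var}
\Var w_\eta\le e^2\eta^{-1}\Var v.
\end{equation}

\textbf{Step 3. Comparison of two scales.} Suppose that $\Var v\le1$, that $\eta/2\le\eta'\le\eta$, and that $w_\eta$ and $w_{\eta'}$ have oscillation at most $1$. We claim that, for small $\eta$,
\begin{equation}\label{step}
\osc(w_{\eta'}-w_\eta)\le C\eta^c,
\end{equation}
where $C,c>0$ depend only on $\om$.

Put $D=w_{\eta'}-w_\eta$. Use \eqref{id} with $w=w_\eta$ and $\tilde w=w_{\eta'}$, normalized by $\min g=\min\tilde g=1$. By Step 1, the function $\eta'w_{\eta'}-\eta w_\eta$ vanishes somewhere, and its oscillation is at most $2\eta$. Thus $|\mathcal L_gr|\le2e^2\eta$, and so $\|e^{t\mathcal L_g}r-r\|_\infty\le2e^2t\eta$.

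Fix $a\in(1/\nu,1/2)$, and take $L=\eta^{-a}$ and $t=\eta^{-a-1/2}$. Applying \eqref{nash} along each orbit gives
\[
|D(x+n\cdot\om)-D(x)|\le\epsilon:=C\big(\eta^{1/2-a}+\eta^{\alpha(1/2-a)/2}\big)\qquad(x\in\T,\ |n|\le L).
\]
Divide $\T$ into $\lfloor L^\nu\rfloor$ equal arcs. By Lemma \ref{dense}, on each arc $D$ takes a value at least $\max D-\epsilon$ and a value at most $\min D+\epsilon$. Therefore $\Var D\ge\lfloor L^\nu\rfloor(\osc D-2\epsilon)$. With \eqref{var} this gives $\osc D\le2\epsilon+C\eta^{a\nu-1}$, which proves \eqref{step}.

\textbf{Step 4. Continuation.} Choose $\eta_0\le1$ so small that \eqref{step} applies for $\eta\le\eta_0$ and $\sum_{j\ge0}C(2^{-j}\eta_0)^c\le1/4$. Put $\lambda_0=\eta_0/4$, so that $\osc w_{\eta_0}\le1/4$. If $\osc w_{\eta'}\le1$ for all $\eta'\in[\eta,\eta_0]$, then summing \eqref{step} over dyadic scales gives $\osc w_\eta\le1/2$. By continuity in $\eta$, this bound holds on all of $(0,\eta_0]$.
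\end{proof}

\begin{proof}[Proof of Theorem \ref{bdd}]
Let $\Var v\le\lambda_0$ and fix $x$. Let $v_j$ be the piecewise linear interpolant of $v$ at the points $x-n\cdot\om$, $|n|\le j$. Then $\Var v_j\le\lambda_0$. Let $w_j$ be given by Lemma \ref{corr} for $v_j$ and $\eta=1/j$, and put
\[
g_j(n)=\exp\big(w_j(x-n\cdot\om)-\min w_j\big).
\]
The functions $w_j/j$ are bounded and have oscillation at most $1/j$. Along a subsequence they converge to a constant $-E_0$, and $g_j$ converges pointwise to some $g$. By \eqref{disc},
\[
H_xg=E_0g,\qquad1\le g\le e.
\]
For $\psi\in\ell^2$ it follows that
\[
(\psi,(H_x-E_0)\psi)=\frac12\sum_{|n-m|_1=1}g(n)g(m)\Big|\frac{\psi(n)}{g(n)}-\frac{\psi(m)}{g(m)}\Big|^2.
\]
So $H_x\ge E_0$, and $E_0$ is not an eigenvalue, because $g\notin\ell^2$. Hence $\psi_t=e^{-t(H_x-E_0)}\delta_0$ tends to $0$ in $\ell^2$ as $t\to+\infty$. On the other hand, $H_x$ is bounded on $\ell^1$, so $\sum_ng(n)\psi_t(n)=g(0)$ for all $t$. Thus
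\begin{equation}\label{mass}
\|\psi_t\|_{\ell^1}\ge e^{-1}\qquad(t\ge0).
\end{equation}

Suppose that (1) fails for some $q>d/2$. The Poisson formula
\[
\psi_t=\frac1\pi\int_\R\frac{t}{t^2+y^2}\,e^{-\ii y(H_x-E_0)}\delta_0\,dy
\]
shows that $\|\psi_t\|_q$ is bounded. Since $\|\psi\|_{\ell^1}\le CN^{d/2}\|\psi\|_{\ell^2}+CN^{d/2-q}\|\psi\|_q$ for all $N\ge1$, we get $\psi_t\to0$ in $\ell^1$. This contradicts \eqref{mass}.

Suppose that (2) fails, so that $H_x=U^*DU$ with $D$ diagonal and $U,U^*$ bounded on $\ell^1$. All diagonal entries of $D$ exceed $E_0$. By dominated convergence, $\psi_t=U^*e^{-t(D-E_0)}U\delta_0\to0$ in $\ell^1$. This again contradicts \eqref{mass}.
\end{proof}

\appendix
\section{}

\begin{proof}[Proof of Lemma \ref{wiener}]
Write $A$ for $T_A(x)$, and let $G=A^{-1}$. The family $G$ is norm continuous in $x$ and covariant, so it comes from a kernel. Put $a=A^\sharp$ and $g=G^\sharp\le\Lambda$. Fix $\sigma\in(0,1]$, depending on $d,p,s$, such that $\|a\|_{1,\sigma}\le CM$.

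\textbf{Step 1. The $\ell^1$ norm.} We follow the method of \cite{Sjo95}. Let $\chi(y)=\prod_i\cos(\pi y_i/2)$ on $[-1,1]^d$ and $\chi=0$ elsewhere. For $L\ge1$ and $j\in\Z^d$ put $\chi_j(n)=\chi(n/L-j)$. Then $\sum_j\chi_j^2=1$.

The $n$-th diagonal of $A$ contributes at most $Ca(n)\min\{1,|n|/L\}$ to $\|[A,\chi_j]\chi_i\|$. It contributes only when $|i-j|<2$ or $|i-j-n/L|<2$. So $\|[A,\chi_j]\chi_i\|\le k(j-i)$ for a sequence $k$ with $\|k\|_{\ell^1}\le CL^{-\sigma}$. Choose $L=C'\Lambda^{1/\sigma}$ so that $\Lambda\|k\|_{\ell^1}\le1/2$.

Let $y_j=\sup_x\|\chi_jG\delta_0\|\le\Lambda$. The identity $\chi_jG\delta_0=G\chi_j\delta_0+G[A,\chi_j]G\delta_0$ gives $y\le\Lambda\delta_0+\Lambda k*y$. Iterating, we get $\|y\|_{\ell^1}\le2\Lambda$. Since $g(-n)\le\sum_j\chi_j(n)y_j$, it follows that
\[
\|g\|_{1,0}\le CL^d\Lambda\le C\Lambda^{1+d/\sigma}.
\]

\textbf{Step 2. The weights.} For $n\ne0$ let $\varrho$ be multiplication by $l\mapsto\min\{1,|l|/|n|\}$. Then $G(0,n)=[G,\varrho](0,n)=-(G[A,\varrho]G)(0,n)$. Hence
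\[
g(n)\le\sum_{n_1+n_2+n_3=n}g(n_1)\,a(n_2)\min\{1,|n_2|/|n|\}\,g(n_3).
\]
Let $0<u\le s$ and $u'=\max\{0,u-\sigma\}$. Separating the cases $|n_2|\ge|n|/3$ and $|n_2|<|n|/3$, we find
\[
\la n\ra^u\min\{1,|n_2|/|n|\}\le C\la n_2\ra^s+C|n_2|^\sigma\big(\la n_1\ra^{u'}+\la n_3\ra^{u'}\big).
\]
By Young's inequality,
\[
\|g\|_{p,u}\le\Lambda+C\|g\|_{1,0}^2+C\|g\|_{1,0}\|g\|_{p,u'}.
\]
Starting from $\|g\|_{p,0}\le\|g\|_{1,0}$, we reach $u=s$ in finitely many steps.
\end{proof}

\begin{lem}\label{class}
If $V\in\mathscr P_R$ is real on $\R$, then $V$ or $-V$ is an analytic member of $\sV$, and $|V'|\ge|V|_R$. Conversely, every analytic $V\in\sV$ belongs to $\mathscr P_r$ for some $r>0$.
\end{lem}

\begin{proof}
Letting $a\to0$ in \eqref{PR} gives $|V'|\ge|V|_R$. Being periodic, $V$ therefore has a real pole, and it maps each interval between consecutive poles onto $\R$. By \eqref{PR} there is only one pole modulo $1$.

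Suppose that this pole has order $m\ge2$. Near it, write $1/V=\varphi^m$ with $\varphi$ conformal. For small real $a\ne0$, the implicit function theorem gives a solution $z$ of $\varphi(z-a)=e^{2\pi\ii/m}\varphi(z)$. Then $V(z)=V(z-a)$, contrary to \eqref{PR}. So the pole is simple, and $(V-\ii)/(V+\ii)$ is an analytic diffeomorphism of $\T$ onto the unit circle. This proves the first assertion.

For the converse, write
\[
V(z)-V(z-a)=\frac{\sin\pi(h(z)-h(z-a))}{\sin\pi h(z)\,\sin\pi h(z-a)}.
\]
In a narrow strip the denominator is bounded. There, for $|a|\le1/2$, we also have $c|a|\le|\Re(h(z)-h(z-a))|\le1-c$ with some $c>0$. So the numerator has modulus at least $c'|a|$.
\end{proof}

\end{document}
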